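\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{booktabs,tabularx,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\lcm}{lcm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{publishedinput}[theorem]{Input}

\title[Sharp bounds for monochromatic sums and products]
{Sharp Doubly Exponential Bounds\\for Monochromatic Sums and Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05D10, 11B30}
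\keywords{Arithmetic Ramsey theory, sums and products, Moreira's theorem,
dilation, energy increment, Kronecker's theorem}

\begin{document}

\begin{abstract}
Every finite colouring of the positive integers contains a monochromatic
pair \(\{x+y,xy\}\).  We determine how large \(y\) has to be.  Let \(Y(r)\)
be the least number such that, in every \(r\)-colouring, some
\(3\le y\le Y(r)\) works for infinitely many \(x\).  We prove that
\[
 2^{2^{r/3-2}}<Y(r)\le\exp(Cr^{36}2^r)\qquad(r\ge18),
\]
so that \(\log\log Y(r)\asymp r\).  The same upper bound holds for the
finite Ramsey number \(R(r)\) of the pattern, for which Green and Sawhney
obtained \(\exp\exp(r^{50})\).

If \(x\) and \(y\) are required to have different \(2\)-adic valuations, we
show that the finite Ramsey number is \(\exp(2^{r+O(\log r)})\).  Without
this requirement we prove the superexponential lower bound
\(R(r)\ge\exp(cr\log r/\log\log r)\); the order of \(R(r)\) itself remains
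open.  All proofs are elementary.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:introduction}

Moreira's theorem \cite{Moreira} states that every finite colouring of
\(\N\) contains infinitely many monochromatic triples \(\{x,x+y,xy\}\).
Alweiss \cite{Alweiss} gave a second proof, and Richter \cite{Richter} gave
an analytic proof for the pair
\[
 \{x+y,\ xy\}.
\]
The first two arguments lead to bounds of at least tower type, and the
third gives none.  The quantitative problem for the pair was raised by Green
\cite[Problem~22]{GreenProblems} and by Richter
\cite[Question~7.2]{Richter}.

Let \(R(r)\) be the least \(N\) such that every \(r\)-colouring of
\([N]=\{1,\ldots,N\}\) contains a monochromatic pair \(\{x+y,xy\}\) with
\(x>y>2\).  Green and Sawhney \cite{GreenSawhney} proved that
\begin{equation}\label{eq:GS}
 \tfrac12(3^r+7)<R(r)\le\lceil\exp\exp(r^{50})\rceil
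\end{equation}
for large \(r\).  They observed that an exponent below \(10\) seems to be
out of reach of their argument.  Their lower bound leaves it undecided
whether a second exponential belongs to the problem at all.

We replace the exponent \(50\) by \(1\), and we prove that both the second
exponential and the exponent \(1\) are necessary for the size of \(y\).
Moreira's argument keeps \(y\) fixed while \(x\) runs through an infinite
set.  Accordingly, let \(Y(r)\) be the least \(Y\) with the following
property: for every \(r\)-colouring of \(\N\) there is an integer
\(3\le y\le Y\) such that \(\{x+y,xy\}\) is monochromatic for infinitely
many \(x\).

\begin{theorem}[Size of the multiplier]\label{thm:multiplier}
There is an absolute constant \(C\) such that, for every \(r\ge18\),
\begin{equation}\label{eq:multiplier}
 2^{2^{r/3-2}}<Y(r)\le\exp(Cr^{36}2^r).
\end{equation}
In particular, \(\log\log Y(r)\asymp r\).
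\end{theorem}

The lower bound concerns a single colouring of all of \(\N\).  It excludes
every \(y\) in the stated range for all sufficiently large \(x\).  The
colouring behind \eqref{eq:GS} separates integers by size, and so it gives
no information on \(Y(r)\).

For the finite problem we improve both sides of \eqref{eq:GS}.

\begin{theorem}[The finite Ramsey number]\label{thm:finite}
There are absolute constants \(c,C>0\) such that, for all sufficiently
large \(r\),
\begin{equation}\label{eq:finite}
 \exp\left(\frac{cr\log r}{\log\log r}\right)
 \le R(r)\le\exp(Cr^{36}2^r).
\end{equation}
\end{theorem}

Thus no bound of the form \(C^r\) holds.  We do not close the gap in
\eqref{eq:finite}.  It does close, with the exact base in the second
exponent, once one kind of solution is set aside.  Write \(v(n)\) for the
\(2\)-adic valuation of \(n\), and define \(R^*(r)\) as \(R(r)\) with the
extra condition \(v(x)\ne v(y)\).

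\begin{theorem}[Unequal valuations]\label{thm:unequal}
There is an absolute constant \(C\) such that, for every \(r\ge2\),
\[
 2^{2^{r-1}}\le R^*(r)\le\exp(Cr^{36}2^r).
\]
In particular, \(\log_2\log R^*(r)=r+O(\log r)\).
\end{theorem}

The three upper bounds come from one statement, which holds at every
sufficiently large location.

\begin{theorem}[Solutions at every scale]\label{thm:every-scale}
For every \(r\ge2\) there is an integer \(Z\le\exp(Cr^{36}2^r)\), with
\(C\) absolute, for which the following holds.  If \(U\ge Z\) is an
integer, then every \(r\)-colouring of \([U,UZ]\cap\N\) contains a
monochromatic pair \(\{x+y,xy\}\) with
\[
 2<y<Z,\qquad x\ge U,\qquad v(x)<v(y).
\]
\end{theorem}

All constants are effective.  We have not tried to reduce the power \(36\).

\begin{table}[t]
\centering
\caption{Bounds for monochromatic \(\{x+y,xy\}\) with \(r\) colours.}
\label{tab:comparison}
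\small
\begin{tabularx}{\textwidth}{@{}llXX@{}}
\toprule
Result & quantity & lower bound & upper bound\\
\midrule
Moreira; Alweiss & \(R(r)\) & -- & tower type or worse\\
Green--Sawhney & \(R(r)\) & \((3^r+7)/2\) & \(\exp\exp(r^{50})\)\\
Theorem~\ref{thm:multiplier} & \(Y(r)\) & \(2^{2^{r/3-2}}\)
 & \(\exp(Cr^{36}2^r)\)\\
Theorem~\ref{thm:finite} & \(R(r)\) & \(r^{cr/\log\log r}\)
 & \(\exp(Cr^{36}2^r)\)\\
Theorem~\ref{thm:unequal} & \(R^*(r)\) & \(2^{2^{r-1}}\)
 & \(\exp(Cr^{36}2^r)\)\\
\bottomrule
\end{tabularx}
\end{table}

\medskip
\paragraph{\emph{From products to sums.}}
We follow the plan of Richter and of Green and Sawhney.  One first finds
many monochromatic pairs \(\{bn,b'n\}\) with \(b^2\mid b'\).  With \(x=bn\)
and \(y=b'/b\), these have the form \(\{x,xy\}\).  One then moves \(x\) to
\(x+y\) by comparing the colour class with its averages on progressions.
The comparison uses an energy increment and a lower bound of maximal type,
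both as in \cite{GreenSawhney}.

\medskip
\paragraph{\emph{A shift divisible by every dilation.}}
In \cite{GreenSawhney} the variable \(n\) carries logarithmic measure, and
dilation invariance is recovered on average over primes from Elliott's
inequality.  We take \(n=du\) instead, with \(d\) in a box of small prime
powers and \(u\) in a long interval, and we make the shift divisible by
every \(d\).  The law of \(n\) is then almost invariant under the shift and
under each individual dilation.  This permits a finite version of the van
der Corput argument that Bergelson and Moreira \cite{BergelsonMoreira} used
for the affine group of a field.  No exponential sums are needed.

\medskip
\paragraph{\emph{One squaring per colour.}}
The condition \(b^2\mid b'\) doubles \(\log b\) at each link of the chain
of multipliers.  We place the whole energy increment inside one random
factor of size \(\exp(r^{O(1)})\), so that it consumes no links.  The chain
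needs only the \(r+1\) terms required by the pigeonhole principle.  This
accounts for the factor \(2^r\).

\medskip
\paragraph{\emph{One character per valuation level.}}
Colouring \(n\) by the dyadic size of \(v(n)\) removes all solutions except
those with \(v(x)=v(y)\ge1\).  For these solutions the colour of \(xy\)
reveals the dyadic size of \(v(y)\).  On each colour class we therefore
choose a real \(t\) for which \(t\log y\) is far from an integer whenever
\(y\le Y\) has a valuation of that size.  Three arcs for \(t\log n\) modulo
one then separate \(x+y\) from \(xy\).  The use of Kronecker's theorem to
make \(n^{it}\) imitate a prescribed multiplicative function is familiar
from \cite[Appendix~B]{MRT}.  For other valuation obstructions to
sum--product patterns, see \cite{DiNasso}.

\medskip
Section~\ref{sec:inputs} fixes notation and parameters.
Sections~\ref{sec:model}--\ref{sec:transfer} establish the passage from
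products to sums, and Section~\ref{sec:upper} deduces the upper bounds.
Section~\ref{sec:lower} constructs the colourings for the lower bounds.
Section~\ref{sec:consequences} gives a corollary and describes what is left
open.  An appendix tabulates the parameters.

\section{Notation and published inputs}\label{sec:inputs}

Put \(e(\alpha)=\exp(2\pi i\alpha)\), and let \(\|\alpha\|\) be the
distance from \(\alpha\in\R\) to the nearest integer.  The symbol
\(\log_2\) denotes the logarithm to base two.  An average
\(\E_{t\in I}\) over a finite set is uniform.  Implied constants are
absolute.  We quote only one result.

\begin{publishedinput}[Chebyshev's bound]\label{input:chebyshev}
For every integer \(m\ge2\), one has \(\log\lcm(1,\ldots,m)\ll m\).
\end{publishedinput}

See \cite[Theorem~414]{HardyWright}.

\subsection{The box of prime powers}

Throughout Sections~\ref{sec:model}--\ref{sec:upper}, \(K\ge4\) is an
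integer, and
\begin{equation}\label{eq:parameters}
 \begin{gathered}
 P=\lcm(1,\ldots,2K),\qquad W=P^3,\\
 D=\prod_{p\le2K}p^{2K^2},\qquad B=DPW^{6K}.
 \end{gathered}
\end{equation}
We have \(P\ge2K\) and \(D\le P^{2K^2}\).  Input~\ref{input:chebyshev}
gives
\begin{equation}\label{eq:B-size}
 \log B\ll K^3.
\end{equation}
Let
\[
 \Phi=\Bigl\{\prod_{p\le2K}p^{e_p}:0\le e_p<2K^2\Bigr\}.
\]
Every element of \(\Phi\) divides \(D\).

\subsection{The random multiplier}\label{sec:multiplier}

For \(0\le k\le2K\), put
\begin{equation}\label{eq:windows}
 \begin{gathered}
 V_k=W^{6K-3k},\qquad L_k=W^kV_k=W^{6K-2k},\\
 I_k=\{W^kw:w\in\Z,\ 0\le w<V_k\}.
 \end{gathered}
\end{equation}
As \(k\) increases by one, the step of \(I_k\) is multiplied by \(W\), and
its span \(L_k\) is divided by \(W^2\).

Choose \(k\) uniformly from \(\{1,3,\ldots,2K-1\}\).  Given \(k\), choose
\(z\) uniformly from \(W^k+I_k\).  Independently, choose \(a\) uniformly
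from \([K]\).  Set
\begin{equation}\label{eq:xi}
 \xi=az.
\end{equation}
Then \(W^k\mid\xi\), and
\begin{equation}\label{eq:xi-size}
 1\le\xi\le KL_k\le W^{6K}.
\end{equation}

\section{A finite model for translation and dilation}\label{sec:model}

Let \(U\) be a positive integer.  Give
\[
 \Omega=\Phi\times\{U,\ldots,2U-1\}
\]
its uniform probability measure \(\mu\), and put \(n(d,u)=du\).  We write
\(\|\cdot\|_2\) for the norm in \(L^2(\mu)\).

Let \(\lambda\) be a positive multiple of \(DP\).  Define a permutation
\(T\) of \(\Omega\) by
\[
 T(d,u)=(d,u'),\qquad u'\equiv u+\frac{\lambda}{Pd}\pmod U.
\]
Put
\[
 \Omega_0=\{(d,u)\in\Omega:Pd\in\Phi\}.
\]
For each positive divisor \(b\) of \(P\), define an injection
\(M_b:\Omega_0\to\Omega\) by \(M_b(d,u)=(bd,u)\).

\begin{lemma}[Affine relations]\label{lem:affine}
The following statements hold.
\begin{enumerate}
\item For every integer \(t\ge0\), one has
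\(n(T^{Pt}\omega)=n(\omega)+\lambda t\) outside a set of measure at most
\(\lambda t/U\).
\item The set \(\Omega_0\) is \(T\)-invariant, and
\(\mu(\Omega_0)\ge1-1/K\).
\item For \(b\mid P\), \(t\in\Z\) and \(\omega\in\Omega_0\),
\begin{equation}\label{eq:commutation}
 n(M_b\omega)=b\,n(\omega),\qquad T^{bt}M_b\omega=M_bT^t\omega.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The map \(T^{Pt}\) adds \(\lambda t/d\) to \(u\), unless
\(u+\lambda t/d\ge2U\).  For each \(d\), the latter happens for at most
\(\lambda t\) values of \(u\).  This proves~(1).

The set \(\Omega_0\) is invariant because \(T\) does not change \(d\).  The
number of prime factors of \(P\), counted with multiplicity, is the number
of prime powers up to \(2K\), and so is at most \(2K\).  A union bound over
the coordinates of \(\Phi\) gives
\(\mu(\Omega\setminus\Omega_0)\le2K/(2K^2)\), proving~(2).

The first identity in~(3) is immediate.  In the second, both sides have
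first coordinate \(bd\) and second coordinate congruent to
\(u+t\lambda/(Pd)\) modulo \(U\).
\end{proof}

\section{Nested progressions and the energy increment}\label{sec:energy}

For a real function \(\phi\) on \(\Omega\), define
\[
 A_k\phi(\omega)=\E_{s\in I_k}\phi(T^s\omega).
\]
Fix \(F:\Omega\to\{0,1\}\).  For odd \(k\) with \(1\le k\le2K-1\), put
\[
 g_k=A_{k+1}F.
\]
We show that \(g_k\) is rarely small on the support of \(F\), and that it
is almost invariant under \(T^{P\xi}\).

\begin{lemma}[Translation of a progression]\label{lem:translation}
Let \(\phi:\Omega\to[0,1]\), let \(q\) be a nonzero integer, let
\(0\le k\le2K\), and let \(t\) be a multiple of \(qW^k\).  For every
\(\omega\in\Omega\),
\[
 \left|\E_{s\in I_k}
 \bigl(\phi(T^{qs+t}\omega)-\phi(T^{qs}\omega)\bigr)\right|
 \le\frac{|t|}{L_k}.
\]
\end{lemma}

\begin{proof}
Write \(t=qW^kj\).  We are comparing the averages of the \([0,1]\)-valued
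sequence \(w\mapsto\phi(T^{qW^kw}\omega)\) over \([j,j+V_k)\) and
\([0,V_k)\).  They differ by at most \(|j|/V_k=|t|/(|q|L_k)\).
\end{proof}

\begin{lemma}[Small averages on the support]\label{lem:popular}
For \(\eta>0\) and \(0\le k\le2K\),
\[
 \mu\{\omega:F(\omega)=1,\ A_kF(\omega)\le\eta\}\le\eta.
\]
\end{lemma}

\begin{proof}
Call this set \(E\), and put \(S=T^{W^k}\).  Fix \(\omega\), and consider
the integers \(0\le w<V_k\) with \(S^w\omega\in E\).  If there are any, let
\(w_0\) be the least.  All of them lie in \([w_0,w_0+V_k)\) and satisfy
\(F(S^w\omega)=1\).  Their number is therefore at most
\[
 V_k\,A_kF(S^{w_0}\omega)\le\eta V_k.
\]
The mean of this number over \(\omega\) is \(V_k\mu(E)\).
\end{proof}

\begin{lemma}[Almost invariance]\label{lem:energy}
With \(k\) and \(\xi\) chosen as in Section~\ref{sec:multiplier},
\[
 \E_{k,\xi}\|g_k\circ T^{P\xi}-g_k\|_2\le3K^{-1/2}.
\]
\end{lemma}

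\begin{proof}
Put \(G_k=A_{k-1}g_k\).  Since \(T\) preserves \(\mu\), expanding the
square gives
\begin{equation}\label{eq:variance}
 \Delta_k:=\E_{t\in I_{k-1}}\|g_k\circ T^t-G_k\|_2^2
 =\|g_k\|_2^2-\|G_k\|_2^2.
\end{equation}
Every element of \(I_{k+1}\) is a multiple of \(W^{k-1}\) lying in
\([0,W^{-4}L_{k-1})\).  By Lemma~\ref{lem:translation}, the functions
\(G_k\) and \(A_{k-1}F\) differ pointwise by at most \(W^{-4}\).  Both take
values in \([0,1]\), so
\[
 \Delta_k\le\|A_{k+1}F\|_2^2-\|A_{k-1}F\|_2^2+2W^{-4}.
\]
The sum over the \(K\) odd values of \(k\) telescopes, and is at most
\(1+2KW^{-4}\le2\).  Hence, by Cauchy--Schwarz,
\begin{equation}\label{eq:energy}
 \E_k\Delta_k^{1/2}\le(2/K)^{1/2}.
\end{equation}

Now fix \(k\) and \(\xi\), and put \(s=P\xi\).  This is a multiple of
\(W^{k-1}\), and \eqref{eq:xi-size} gives
\[
 0<s\le PKL_k\le WL_k=L_{k-1}/W.
\]
Lemma~\ref{lem:translation} shows that
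\(|G_k\circ T^s-G_k|\le1/W\) everywhere.  For any \(t\in I_{k-1}\),
\[
 \|g_k\circ T^s-g_k\|_2
 =\|g_k\circ T^{t+s}-g_k\circ T^t\|_2
 \le2\|g_k\circ T^t-G_k\|_2+\frac1W.
\]
Averaging in \(t\) and using \eqref{eq:variance} bounds the left side by
\(2\Delta_k^{1/2}+1/W\).  The lemma follows from \eqref{eq:energy} and
\(W\ge8K^3\).
\end{proof}

\section{Transfer from products to sums}\label{sec:transfer}

The difference \(F-g_k\) is removed by Cauchy--Schwarz in the dilation
\(a\).  The first step, which makes the unknown function independent of
\(a\), is that of the Daboussi--K\'atai criterion \cite{Katai}.

\begin{lemma}[Removal of the uniform part]\label{lem:uniform}
Fix an odd \(k\) with \(1\le k\le2K-1\).  For every \(h:\N\to[0,1]\),
\begin{equation}\label{eq:uniform}
 \left|\E_{a\in[K]}\E_{z\in W^k+I_k}\int_\Omega
 (F-g_k)(T^{Paz}\omega)\,h(az\,n(\omega))\dd\mu(\omega)\right|
 \le2K^{-1/2}.
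\end{equation}
\end{lemma}

\begin{proof}
Put \(\phi=F-g_k\), so that \(|\phi|\le1\).  Let \(q\) be a positive or
negative divisor of \(W\).  Each \(t\in I_{k+1}\) is a multiple of \(qW^k\)
with \(0\le t<W^{-2}L_k\).  Apply Lemma~\ref{lem:translation} to \(F\) at
the point \(T^{qW^k}\omega\), and average over \(t\in I_{k+1}\).  We obtain
\begin{equation}\label{eq:no-bias}
 \left|\E_{z\in W^k+I_k}\phi(T^{qz}\omega)\right|\le W^{-2}
 \qquad(\omega\in\Omega).
\end{equation}

For \(a\in[K]\), define \(\phi_a=\phi\circ M_{P/a}\) on \(\Omega_0\).  In
the term of \eqref{eq:uniform} indexed by \(a\), restrict the integral to
\(M_{P/a}\Omega_0\).  By Lemma~\ref{lem:affine}(2), this changes it by at
most \(1/K\).  For \(\omega\in\Omega_0\), the relations
\eqref{eq:commutation} give
\[
 \phi(T^{Paz}M_{P/a}\omega)=\phi_a(T^{a^2z}\omega),\qquad
 az\,n(M_{P/a}\omega)=Pz\,n(\omega).
\]
Thus the left side of \eqref{eq:uniform} is at most \(|\Sigma|+1/K\), where
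\[
 \Sigma=\E_z\int_{\Omega_0}h(Pz\,n(\omega))\,
 \E_{a\in[K]}\phi_a(T^{a^2z}\omega)\dd\mu(\omega).
\]
Cauchy--Schwarz and the \(T\)-invariance of \(\Omega_0\) yield
\begin{align*}
 |\Sigma|^2
 &\le\E_{a,a'\in[K]}\E_z\int_{\Omega_0}
 \phi_a(T^{a^2z}\omega)\,\phi_{a'}(T^{a'^2z}\omega)\dd\mu(\omega)\\
 &=\E_{a,a'\in[K]}\int_{\Omega_0}\phi_{a'}(\omega)\,
 \E_z\phi_a(T^{(a^2-a'^2)z}\omega)\dd\mu(\omega).
\end{align*}
The terms with \(a=a'\) contribute at most \(1/K\).  If \(a\ne a'\), then
\eqref{eq:commutation} gives
\[
 \phi_a(T^{(a^2-a'^2)z}\omega)=\phi(T^{qz}M_{P/a}\omega),\qquad
 q=\frac Pa\,(a-a')(a+a').
\]
Each of the three factors of \(q\) divides \(P\), so \(q\mid W\) and
\eqref{eq:no-bias} applies.  Therefore
\[
 |\Sigma|+\frac1K\le\left(\frac1K+\frac1{W^2}\right)^{1/2}+\frac1K
 \le2K^{-1/2},
\]
since \(K\ge4\) and \(W^2\ge K\).
\end{proof}

\begin{proposition}[Product-to-sum transfer]\label{prop:transfer}
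Let \(\lambda\) be a positive multiple of \(DP\), and let
\(U\ge K\lambda W^{6K}\).  Let \(n=n(\omega)\), where \(\omega\) is uniform
on \(\Omega\) and independent of \(k,a,z\).  If \(f,h:\N\to\{0,1\}\)
satisfy
\[
 \E f(n)h(n\xi)\ge\delta>0,
\]
then
\begin{equation}\label{eq:transfer}
 \E f(n+\lambda\xi)h(n\xi)\ge\frac{\delta^2}4-6K^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Take \(F(\omega)=f(n(\omega))\).  By Lemma~\ref{lem:popular}, applied for
each value of \(k\), the event
\(\{F(\omega)=1,\ g_k(\omega)\le\delta/2\}\) has probability at most
\(\delta/2\).  So with probability at least \(\delta/2\) we have both
\(g_k(\omega)>\delta/2\) and \(h(n\xi)=1\).  Hence
\[
 \E g_k(\omega)h(n\xi)\ge\delta^2/4.
\]
Lemma~\ref{lem:energy} now gives
\[
 \E g_k(T^{P\xi}\omega)h(n\xi)\ge\delta^2/4-3K^{-1/2},
\]
and Lemma~\ref{lem:uniform}, averaged over \(k\), gives
\[
 \E F(T^{P\xi}\omega)h(n\xi)\ge\delta^2/4-5K^{-1/2}.
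\]
By Lemma~\ref{lem:affine}(1) and \eqref{eq:xi-size}, the identity
\(F(T^{P\xi}\omega)=f(n+\lambda\xi)\) fails with probability at most
\(\lambda W^{6K}/U\le1/K\).  This proves \eqref{eq:transfer}.
\end{proof}

The laws of \(n\) and \(\xi\) do not depend on \(\lambda\), and neither
does the error in \eqref{eq:transfer}.  We may therefore select \(\lambda\)
after applying the pigeonhole principle.

\section{Parameter choice and proof of the upper bounds}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:every-scale}]
Take
\begin{equation}\label{eq:K-choice}
 K=800r^{12},\qquad Z=B^{2^r}.
\end{equation}
By \eqref{eq:B-size}, \(\log Z\ll r^{36}2^r\).  Let \(U\ge Z\), and extend
the given colouring arbitrarily to \(\chi:\N\to[r]\).

Let \(n=du\) with \((d,u)\) uniform on \(\Omega\).  Let
\(\xi_1,\ldots,\xi_r\) be copies of \(\xi\), independent of each other and
of \((d,u)\).  Define
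\begin{equation}\label{eq:chain}
 b_0=1,\qquad b_j=b_{j-1}^2\,DP\,\xi_j\quad(1\le j\le r).
\end{equation}
Since \(DP\xi_j\le B\), induction gives
\begin{equation}\label{eq:chain-size}
 b_j\le B^{2^j-1}.
\end{equation}

In every outcome, two of the \(r+1\) integers \(b_0n,\ldots,b_rn\) have the
same colour.  There are \(r\binom{r+1}2\le r^3\) choices of a colour and a
pair of indices.  Hence some colour \(\gamma\) and some \(i<j\) satisfy
\[
 \PP\bigl(\chi(b_in)=\chi(b_jn)=\gamma\bigr)\ge r^{-3}.
\]
Fix values of \(\xi_1,\ldots,\xi_{j-1}\) for which the conditional
probability is still at least \(r^{-3}\).  Now \(b_i\) and \(b_{j-1}\) are
constants, while the joint law of \(n\) and \(\xi_j\) is unchanged.  Put
\[
 f(m)=\1_{\chi(b_im)=\gamma},\qquad
 h(m)=\1_{\chi(b_{j-1}^2DPm)=\gamma},\qquad
 \lambda=\Bigl(\frac{b_{j-1}}{b_i}\Bigr)^2DP.
\]
Then \(\E f(n)h(n\xi_j)\ge r^{-3}\).  Since \(b_i\mid b_{j-1}\), the number
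\(\lambda\) is a multiple of \(DP\).  Also
\[
 K\lambda W^{6K}\le Kb_{j-1}^2B\le KB^{2^j-1}\le Z\le U.
\]
Proposition~\ref{prop:transfer} therefore gives
\begin{equation}\label{eq:positive}
 \E f(n+\lambda\xi_j)h(n\xi_j)\ge\frac1{4r^6}-6K^{-1/2}>K^{-1/2},
\end{equation}
where we used \(800>28^2\).

We next discard the outcomes with \(v(n)\ge v(\lambda)\).  We have
\(v(d)<2K^2\) and \(v(\lambda)\ge2K^2+v(P)\).  In such an outcome \(u\) is
therefore divisible by \(2^{v(P)+1}\), which exceeds \(2K\).  The
probability of this is at most \(1/(2K)+1/U\le1/K\).  By
\eqref{eq:positive}, some outcome satisfies
\begin{equation}\label{eq:outcome}
 f(n+\lambda\xi_j)=h(n\xi_j)=1,\qquad v(n)<v(\lambda).
\end{equation}

For this outcome, set
\[
 x=b_in,\qquad y=\frac{b_j}{b_i}=b_i\lambda\xi_j.
\]
Then
\[
 x+y=b_i(n+\lambda\xi_j),\qquad xy=b_{j-1}^2DP\,n\xi_j.
\]
By \eqref{eq:outcome}, both numbers have colour \(\gamma\), and
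\(v(x)<v(y)\).  Moreover,
\[
 2<DP\le y\le b_j<Z\le U\le x.
\]
Finally, \eqref{eq:chain-size} and \(2D\le B\) give
\[
 U\le x+y\le xy=b_jn\le B^{2^r-1}\cdot2DU\le UZ.
\]
Both numbers thus lie in the interval that was originally coloured.
\end{proof}

\begin{proof}[Proof of the upper bounds in
Theorems~\ref{thm:multiplier}--\ref{thm:unequal}]
Taking \(U=Z\) gives \(R(r)\le R^*(r)\le Z^2\).  For a colouring of \(\N\),
let \(U\) tend to infinity.  We obtain solutions with \(x\) arbitrarily
large and \(2<y<Z\).  One value of \(y\) occurs infinitely often, so
\(Y(r)\le Z\).
\end{proof}

\section{Valuation levels and archimedean characters}\label{sec:lower}

\subsection{Unequal valuations}

Define
\[
 \lev(n)=
 \begin{cases}
 0,&n\text{ odd},\\
 1+\lfloor\log_2v(n)\rfloor,&n\text{ even}.
 \end{cases}
\]
Thus \(\lev(n)=j\ge1\) means that \(2^{j-1}\le v(n)<2^j\).

\begin{lemma}[Levels of a sum and a product]\label{lem:levels}
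Let \(x,y\in\N\).
\begin{enumerate}
\item If \(v(x)\ne v(y)\), then \(\lev(x+y)\le\lev(y)\) and
\(\lev(x+y)<\lev(xy)\).
\item If \(v(x)=v(y)=0\), then \(\lev(xy)=0<\lev(x+y)\).
\item If \(v(x)=v(y)\ge1\), then \(\lev(xy)=\lev(y)+1\).
\end{enumerate}
\end{lemma}

\begin{proof}
In~(1) we have \(v(x+y)=\min\{v(x),v(y)\}\) and \(v(xy)>2v(x+y)\).  In~(2)
the product is odd and the sum is even.  In~(3) we have \(v(xy)=2v(y)\).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:unequal}]
If \(n<2^{2^{r-1}}\), then \(0\le\lev(n)\le r-1\).  So \(\lev\) is an
\(r\)-colouring of these integers.  By Lemma~\ref{lem:levels}(1), it has no
monochromatic pair \(\{x+y,xy\}\) with \(v(x)\ne v(y)\).
\end{proof}

\subsection{A character that detects the valuation}

We need Kronecker's theorem for the logarithms of the primes, with a bound
on \(t\).  Sharper bounds go back to Tur\'an \cite{Turan}.  We give a short
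proof of a crude one, by the positive-kernel method of Bohr and Jessen
\cite{BohrJessen}.

\begin{lemma}[Effective Kronecker approximation]\label{lem:kronecker}
Let \(Y\ge3\) be an integer, and let \(\theta\in\R\).  There is
\(t\in[0,\exp(Y^6)]\) such that
\begin{equation}\label{eq:kronecker}
 \|t\log y-v(y)\theta\|\le\frac{\log_2Y}{Y}\qquad(y\in[Y]).
\end{equation}
\end{lemma}

\begin{proof}
Put \(\theta_2=\theta\), and \(\theta_p=0\) for odd primes \(p\).  With
\(H=Y^4\), let
\[
 Q(t)=\prod_{p\le Y}\cos^{2H}\bigl(\pi(t\log p-\theta_p)\bigr).
\]
The expansion
\[
 \cos^{2H}(\pi\alpha)=4^{-H}\sum_{|m|\le H}\binom{2H}{H+m}e(m\alpha)
\]
has nonnegative coefficients with sum one.  Its constant coefficient is at
least \(1/(2H+1)\ge Y^{-5}\).  Consequently
\[
 Q(t)=\sum_{\mathbf m}c_{\mathbf m}\,
 e\Bigl(t\sum_{p\le Y}m_p\log p\Bigr),\qquad
 \sum_{\mathbf m}|c_{\mathbf m}|=1,\qquad c_{\mathbf 0}\ge Y^{-5Y},
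\]
where \(|m_p|\le H\) for all \(p\).  If \(\mathbf m\ne\mathbf 0\), then
\(\sum_pm_p\log p\) is the logarithm of a ratio of two distinct positive
integers, each at most \(Y^{Y^5}\).  Its absolute value is therefore at
least \(Y^{-Y^5}\).

Put \(T_0=Y^{5Y+Y^5}\), which is at most \(\exp(Y^6)\).  Termwise
integration gives
\[
 \frac1{T_0}\int_0^{T_0}Q(t)\dd t
 \ge Y^{-5Y}-\frac{Y^{Y^5}}{\pi T_0}
 \ge\frac12Y^{-5Y}>\exp(-\pi^2Y^2).
\]
Choose \(t\in[0,T_0]\) with \(Q(t)>\exp(-\pi^2Y^2)\).  Every factor of
\(Q\) lies in \([0,1]\), and
\(\cos^{2H}(\pi\alpha)\le\exp(-\pi^2H\|\alpha\|^2)\).  It follows that
\[
 \|t\log p-\theta_p\|\le1/Y\qquad(p\le Y).
\]
An integer \(y\le Y\) has at most \(\log_2Y\) prime factors, counted with
multiplicity.  Summing over them proves \eqref{eq:kronecker}.
\end{proof}

\subsection{All small multipliers}

\begin{proposition}[A colouring of all positive integers]
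\label{prop:colouring}
Let \(Y\ge2^{10}\) be an integer, and put \(X_0=Y^2\exp(Y^6)\).  There is a
colouring \(\chi_Y\) of \(\N\) with at most \(3\log_2\log_2Y+6\) colours
such that
\[
 \chi_Y(x+y)\ne\chi_Y(xy)\qquad(1\le y\le Y,\ x\ge X_0).
\]
\end{proposition}

\begin{proof}
Put \(J=1+\lfloor\log_2\log_2Y\rfloor\), so that \(\lev(y)\le J\) for all
\(y\le Y\).  For \(1\le j\le J\), let \(t_j\) be given by
Lemma~\ref{lem:kronecker} with
\[
 \theta=\vartheta_j:=\frac1{3\cdot2^{j-1}-1}.
\]
Use one colour for level \(0\), one for level \(1\), and one for all levels
at least \(J+2\).  If \(\lev(n)=j+1\) with \(1\le j\le J\), give \(n\) the
colour
\[
 \bigl(j,\ \lfloor3\{t_j\log n\}\rfloor\bigr),
\]
where the braces denote the fractional part.  The number of colours is
at most \(3J+3\le3\log_2\log_2Y+6\).

Suppose that \(y\le Y\), \(x\ge X_0\), and \(\chi_Y(x+y)=\chi_Y(xy)\).  In
cases (1) and (2) of Lemma~\ref{lem:levels}, the sum and the product have
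different levels, and the smaller level is at most \(J\).  Their colours
would then differ.  Hence \(v(x)=v(y)\ge1\).  With \(j=\lev(y)\), the
product has level \(j+1\), and so the sum has level \(j+1\) too.  Equality
of their colours implies
\begin{equation}\label{eq:same-arc}
 \|t_j\log(xy)-t_j\log(x+y)\|<\frac13.
\end{equation}

Put \(m=2^{j-1}\).  Then \(m\le v(y)\le2m-1\) and \(m\le\log_2Y\).  Since
\(\vartheta_j=1/(3m-1)\),
\begin{equation}\label{eq:far}
 \|v(y)\vartheta_j\|\ge\frac m{3m-1}\ge\frac13+\frac1{9\log_2Y}.
\end{equation}
On the other hand,
\[
 t_j\log(xy)-t_j\log(x+y)=t_j\log y-t_j\log(1+y/x),
\]
and \(0\le t_j\log(1+y/x)\le t_jY/X_0\le1/Y\).  By \eqref{eq:kronecker} and
\eqref{eq:far}, the left side of \eqref{eq:same-arc} is at least
\[
 \frac13+\frac1{9\log_2Y}-\frac{1+\log_2Y}{Y}.
\]
This exceeds \(1/3\) for \(Y\ge2^{10}\), which is a contradiction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:multiplier}]
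For \(r\ge18\), take \(Y=\lfloor2^{2^{r/3-2}}\rfloor\).  Then
\(Y\ge2^{16}\), and \(\chi_Y\) uses at most \(r\) colours.  For each
\(y\le Y\), only finitely many \(x\) give a monochromatic pair.  Thus
\(Y(r)\ge Y+1\).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:finite}]
Let \(r\) be large, put \(Y=\lfloor r^{1/7}\rfloor\), and take \(X_0\) and
\(\chi_Y\) from Proposition~\ref{prop:colouring}.  Colour \(n\in[N]\) from
two disjoint palettes:
\[
 n\longmapsto
 \begin{cases}
 \lfloor\log n/\log(3/2)\rfloor,&n\le2X_0,\\[2pt]
 \bigl(\chi_Y(n),\lfloor\log n/\log(Y/2)\rfloor\bigr),&n>2X_0.
 \end{cases}
\]
Suppose \(x>y>2\) and \(xy\le N\).  Then
\begin{equation}\label{eq:ratio}
 \frac{xy}{x+y}>\frac y2\ge\frac32,
\end{equation}
so the pair is not monochromatic in the first palette.  If both numbers use
the second palette, then \(x>X_0\).  For \(y\le Y\) their first coordinates
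differ by Proposition~\ref{prop:colouring}.  For \(y>Y\) their second
coordinates differ by \eqref{eq:ratio}.

The first palette has \(O(Y^6)=O(r^{6/7})\) colours.  The second has at
most
\[
 (3\log_2\log_2Y+6)\left(1+\frac{\log N}{\log(Y/2)}\right)
 \ll(\log\log r)\left(1+\frac{\log N}{\log r}\right)
\]
colours.  If \(c>0\) is a sufficiently small absolute constant, the total
is at most \(r\) whenever \(\log N\le cr\log r/\log\log r\).
\end{proof}

\section{Consequences and the remaining finite gap}\label{sec:consequences}

Theorem~\ref{thm:multiplier} can be restated as a bound on the number of
colours.  Let \(\kappa(Y)\) be the least number of colours in a colouring
of \(\N\) that has only finitely many monochromatic pairs \(\{x+y,xy\}\)
with \(3\le y\le Y\).

\begin{corollary}[Colours needed to exclude small multipliers]
As \(Y\to\infty\),
\[
 \log_2\log Y-O(\log\log\log Y)\le\kappa(Y)\le3\log_2\log Y+O(1).
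\]
\end{corollary}

\begin{proof}
The upper bound is Proposition~\ref{prop:colouring}.  If \(r=\kappa(Y)\),
then \(Y<Y(r)\), so \(\log Y\ll r^{36}2^r\).  Take logarithms, and use the
upper bound to estimate \(\log r\).
\end{proof}

We have not decided whether \(R(r)\) is singly or doubly exponential in a
power of \(r\).  The results above show where the difficulty lies.  The
colouring \(\lev\) uses \(O(\log\log N)\) colours on \([N]\) and leaves
only solutions with \(v(x)=v(y)\).  A singly exponential upper bound would
therefore have to produce solutions of that kind, which the chain
\eqref{eq:chain} does not do.  In the other direction,
Proposition~\ref{prop:colouring} removes such solutions only when \(y\) is
at most a small power of \(\log x\).  A doubly exponential lower bound
would have to remove them for all \(y<x\).

Our upper bounds concern the pair \(\{x+y,xy\}\).  The colour of \(x\) is
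lost in Proposition~\ref{prop:transfer}, so they give no bound for
Moreira's triple.

\appendix
\section{Parameter ledger}

Table~\ref{tab:ledger} lists the parameters of the upper bound and the
place where each is used.  They are chosen in the order shown.  Only
\(\lambda\) depends on the colouring.

\begin{table}[h]
\centering
\caption{Parameters for \(r\) colours.}\label{tab:ledger}
\small
\begin{tabularx}{\textwidth}{@{}llX@{}}
\toprule
parameter & value & role\\
\midrule
\(K\) & \(800r^{12}\) & number of dilations and of energy increments;
 gives \eqref{eq:positive}\\
\(P\) & \(\lcm(1,\ldots,2K)\) & multiple of \(a\), \(a-a'\) and \(a+a'\)
 for distinct \(a,a'\in[K]\)\\
\(W\) & \(P^3\) & multiple of every step \(q\) in
 Lemma~\ref{lem:uniform}\\
\(D\) & \(\prod_{p\le2K}p^{2K^2}\) & common multiple of the box \(\Phi\)\\
\(B\) & \(DPW^{6K}\) & bound for \(b_j/b_{j-1}^2\), with
 \(\log B\ll r^{36}\)\\
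\(Z\) & \(B^{2^r}\) & bound for \(y\)\\
\(U\) & any integer \(\ge Z\) & makes the wrap-around error in
 Lemma~\ref{lem:affine} at most \(1/K\)\\
\(\lambda\) & \((b_{j-1}/b_i)^2DP\) & shift selected by the pigeonhole
 principle\\
\bottomrule
\end{tabularx}
\end{table}

\end{document}
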